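\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=2.8cm,top=3.1cm,bottom=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Convex integer tiles of almost minimal surface area]{Convex integer tiles of almost minimal surface area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a convex polytope whose integer translates tile $\RR^n$ and whose surface area is at most $\sqrt n\,(\log^*n)^{O(\log^*n)}$, where $\log^*$ is the iterated logarithm. The isoperimetric inequality gives a lower bound of order $\sqrt n$, and the previous upper bound, due to Naor and Regev, was $\sqrt n\,e^{O(\sqrt{\log n})}$. The polytope is a linear image of the Voronoi cell of a lattice obtained from $\log^*n$ successive random extensions. The proof rests on an integration by parts which exploits the central symmetry of the facets.
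\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An \emph{integer parallelotope} is a convex body $P\subset\RR^n$ whose translates $P+z$, $z\in\ZZ^n$, cover $\RR^n$ and have disjoint interiors. Such a body has volume one, so the isoperimetric inequality gives
\begin{equation}\label{eq:isop}
\vol_{n-1}(\partial P)\ge n\vol_n(B_2^n)^{1/n}=(1+o(1))\sqrt{2\pi e n}.
\end{equation}
The obvious example, the unit cube, has surface area $2n$. In this note we study how close an integer parallelotope can come to \eqref{eq:isop}.

Without convexity this is the foam problem, which Feige, Kindler and O'Donnell \cite{FKO} connected with parallel repetition. Building on the work of Raz \cite{Raz}, Kindler, O'Donnell, Rao and Wigderson \cite{KORW} constructed a tile for $\ZZ^n$ of surface area $O(\sqrt n)$. Alon and Klartag \cite{AK} gave another proof. Natural restrictions on the tile can change the answer drastically: Braverman and Minzer \cite{BM} showed that for tiles invariant under permutations of the coordinates the optimal order is $n/\sqrt{\log n}$.

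The tiles of \cite{KORW,AK} are not convex. Naor and Regev \cite{NR} proved that there are integer parallelotopes of surface area $n^{1/2+o(1)}$; their proof gives $\sqrt n\,e^{O(\sqrt{\log n})}$. They split $\ZZ^n$ into the kernel of a sparse integer matrix and the corresponding quotient, use the Voronoi cell for the kernel, and treat the quotient recursively. Their work leaves open the true order of growth, and in particular whether $O(\sqrt n)$ is possible.

Our main result determines this order up to a function of the iterated logarithm. Recall that $\log^*n$ is the number of times that $\log_2$ must be applied to $n$ to reach a number which is at most $1$.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is an origin-symmetric integer parallelotope $P\subset\RR^n$ such that
\[
\vol_{n-1}(\partial P)\le(20\log^*n)^{6\log^*n}\sqrt n .
\]
The body $P$ is a linear image of the Voronoi cell of a lattice, and its integer translates meet facet to facet.
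\end{theorem}

Thus the cost of convexity is smaller than $\log n$, than $\log\log n$, and than every fixed iterate of the logarithm. We do not prove the bound $O(\sqrt n)$, and whether the remaining factor can be removed stays open.

Theorem \ref{thm:main} comes from a statement about lattices. For a full-rank lattice $L\subset\RR^n$ with Voronoi cell $V$, write
\[
S(L)=\frac{\vol_{n-1}(\partial V)}{\vol_n(V)}.
\]
If the columns of $M$ form a basis of $L$, then $M^{-1}V$ is an integer parallelotope of surface area at most $\|M\|S(L)$. We therefore want a lattice which has a short basis and for which $S(L)$ is of order $\sqrt n$. These requirements pull in opposite directions. The usual bound on $S(L)$ is $n$ divided by the inradius of $V$, and this is useful only when $L$ has no short vectors. We show that a lattice can have many short vectors whose facets are nevertheless negligible.

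\begin{theorem}\label{thm:lattice}
Let $n$ be sufficiently large, and put $h=\log^*n$ and $\Lambda=(20h)^h$. There is a lattice $L\subset\RR^n$ with
\[
S(L)\le3\Lambda^4\sqrt n
\]
which has a basis $b_1,\dots,b_{n-2h},g_1,\dots,g_{2h}$ with the following properties.
\begin{enumerate}
\item The matrix with columns $b_1,\dots,b_{n-2h}$ has operator norm at most $2\Lambda$.
\item Each $g_i$ is at distance at most $\Lambda$ from the span of the preceding basis vectors.
\end{enumerate}
\end{theorem}

In Section \ref{sec:facets} we bound the area of the facets associated with a family of lattice vectors in terms of the tails of a few linear functionals on $V$. We also deduce Theorem \ref{thm:main} from Theorem \ref{thm:lattice} there.

In Section \ref{sec:extension} we describe the basic construction. Given short, nearly orthonormal lattice vectors $b_j$, we add a new random coordinate which makes them long, but which leaves the vectors $Bb_j-b_{j+1}$ untouched. Here $B$ is a moderately large integer. The new Voronoi cell still remembers the vectors that were removed: at a typical point $x$, only an exponentially small fraction of the numbers $|\ip x{b_j}|$ exceed $1$. This makes the facets of the surviving short vectors exponentially rare. The price is a new family of facets, which come from lattice vectors of intermediate length.

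In Section \ref{sec:iteration} we iterate. The rarer the old facets are, the finer the next extension can be taken at no extra cost in area. The fraction of bad directions therefore decays like a tower of exponentials, and after $\log^*n$ steps it is about $n^{-1/2}$.

Some ingredients are borrowed. Averaging over a random linear congruence goes back to Rogers \cite{Rogers}; see also Loeliger \cite{Loeliger}. The vectors $Bb_j-b_{j+1}$ are the familiar basis of the gadget lattice of Micciancio and Peikert \cite{MP}. Lemma \ref{lem:edges} is a variant of Harper's edge-isoperimetric inequality \cite{Harper}, and Proposition \ref{prop:transfer} uses randomized rounding \cite{RT}. We prove everything that we need from these sources.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm and for the cardinality of a finite set. A sublattice $\Gamma\subset L$ is \emph{primitive} if $\Gamma=L\cap\spn\Gamma$. In that case every basis of $\Gamma$ can be completed to a basis of $L$. The \emph{heights} of a completion $g_1,\dots,g_t$ are the distances from $g_i$ to $\spn(\Gamma,g_1,\dots,g_{i-1})$. The \emph{density} of an $L$-periodic Borel set is its measure with respect to the Haar probability measure on the torus associated with $L$.

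\subsection*{Voronoi cells}
The Voronoi cell of a full-rank lattice $L\subset\RR^n$ is the origin-symmetric polytope
\[
V=\{x\in\RR^n:\ |x|\le|x-v|\text{ for all }v\in L\}.
\]
Its translates by $L$ tile $\RR^n$ facet to facet. Every facet has the form $F_v=V\cap(V+v)$ for a unique nonzero $v\in L$, and its outer normal is $v/|v|$. Since $V=-V$, the facet $F_v$ is invariant under $x\mapsto v-x$, so it is centrally symmetric about $v/2$. Put
\[
\omega_v=\frac{\vol_{n-1}(F_v)}{|v|\vol_n(V)}
\]
when $v$ defines a facet, and $\omega_v=0$ for all other $v\in L$. Then
\begin{equation}\label{eq:S}
S(L)=\sum_{v\in L}\omega_v|v|.
\end{equation}

\subsection*{Two elementary lemmas}
We call $b_1,\dots,b_q$ \emph{nearly orthonormal} if
\[
0.95\,|a|\le\Big|\sum_j a_jb_j\Big|\le1.06\,|a|\qquad\text{for all }a\in\RR^q.
\]

\begin{lemma}\label{lem:margin}
Let $b_1,\dots,b_q$ be nearly orthonormal and let $B\ge20$. Every integer combination $v$ of the vectors $Bb_j-b_{j+1}$, $1\le j<q$, satisfies
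\[
\sum_{j=1}^q\ip v{b_j}^2\,\oo_{\{|\ip v{b_j}|\ge4\}}\ge\frac13|v|^2 .
\]
\end{lemma}

\begin{proof}
Write $v=\sum_{j<q}k_j(Bb_j-b_{j+1})=\sum_jy_jb_j$, and put $k_q=0$. Then $|y-Bk|\le|k|\le0.05B|k|$, so that $|v|\le1.06\cdot1.05\,B|k|$. The Gram matrix $G$ of the $b_j$ satisfies $\|G-\mathrm{Id}\|\le0.1236$. Hence the vector $w=Gy$, whose coordinates are $\ip v{b_j}$, satisfies
\[
|w-Bk|\le(0.1236\cdot1.05+0.05)B|k|\le0.18B|k|.
\]
Let $I=\{j:|w_j|\ge4\}$. Since $k_j$ is an integer and $B\ge20$, we have $|w_j-Bk_j|\ge0.8B|k_j|$ for $j\notin I$. Thus the restriction of $k$ to the complement of $I$ has norm at most $0.225|k|$, and its restriction to $I$ has norm at least $0.97|k|$. The restriction of $w$ to $I$ therefore has norm at least $0.79B|k|\ge|v|/\sqrt3$.
\end{proof}

\begin{lemma}\label{lem:edges}
Let $B\ge2$ be an integer and let $A\subset\ZZ$ be finite and nonempty. The number of unordered pairs in $A$ whose difference is one of $1,B,B^2,\dots$ is at most $2|A|\log_2|A|$.
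\end{lemma}

\begin{proof}
We use induction on $|A|$, the case $|A|=1$ being clear. If all elements of $A$ are congruent modulo $B$, then translating $A$ and dividing by $B$ does not change the number of pairs. We may therefore assume that $A$ splits into at least two nonempty residue classes $A_0,A_1,\dots$, of which $A_0$ is the largest.

A pair with difference $B^j$, $j\ge1$, lies in a single class. A pair with difference $1$ has an element outside $A_0$, and each element lies in at most two such pairs. The total is thus at most
\[
2|A_0|\log_2|A_0|+\sum_{c\ne0}2|A_c|\big(\log_2|A_c|+1\big).
\]
It remains to note that $2|A_c|\le|A|$ for $c\ne0$.
\end{proof}

\section{Facets of Voronoi cells}\label{sec:facets}

The following lemma is our only tool for estimating surface area. The symmetry of the facets is what gives every boundary term the same sign.

\begin{lemma}\label{lem:flux}
Let $L\subset\RR^n$ be a full-rank lattice, and let $X$ be uniformly distributed on its Voronoi cell. For every $u\in\RR^n$,
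\begin{equation}\label{eq:frame}
\sum_{v\in L}\omega_v\ip vu^2=2|u|^2
\end{equation}
and
\begin{equation}\label{eq:tail}
\sum_{v\in L}\omega_v\ip vu^2\,\oo_{\{|\ip vu|\ge4\}}\le4|u|^2\,\PP\big(|\ip Xu|>1\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi:\RR\to\RR$ be Lipschitz, and let $\bar\psi_v$ denote the average of $\psi(\ip xu)$ over $x\in F_v$. The divergence theorem for the vector field $\psi(\ip xu)u$ gives
\begin{equation}\label{eq:div}
|u|^2\,\EE\,\psi'(\ip Xu)=\sum_v\omega_v\ip vu\,\bar\psi_v .
\end{equation}
By the symmetry of $F_v$, the number $\bar\psi_v$ is an average of expressions
\[
\tfrac12\big(\psi(c+t)+\psi(c-t)\big),\qquad c=\tfrac12\ip vu,\quad t\ge0.
\]
Taking $\psi(t)=t$ proves \eqref{eq:frame}.

Now take $\psi(t)=\sgn(t)(|t|-1)_+$. This function is odd and nondecreasing, so $\bar\psi_v$ vanishes or has the sign of $c$. Hence all terms on the right of \eqref{eq:div} are nonnegative. Suppose that $c\ge2$. Then $\psi(c+t)=c+t-1$ and $\psi(c-t)\ge c-t-1$, and so
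\[
\bar\psi_v\ge c-1\ge\tfrac14\ip vu .
\]
The case $c\le-2$ is symmetric, and \eqref{eq:tail} follows.
\end{proof}

Next we pass from a lattice to an integer parallelotope. A few basis vectors are allowed to be long, provided that their heights are small.

\begin{proposition}\label{prop:transfer}
Let $b_1,\dots,b_p,g_1,\dots,g_t$ be a basis of a lattice $L\subset\RR^n$ with Voronoi cell $V$. Assume that the matrix with columns $b_1,\dots,b_p$ has operator norm at most $A$, and that the heights of $g_1,\dots,g_t$ are at most $A$. Then $L$ has a basis matrix $M$ such that
\[
\vol_{n-1}\big(\partial(M^{-1}V)\big)\le(t+1)A\,S(L).
\]
\end{proposition}

\begin{proof}
For any basis matrix $M$, the facet $M^{-1}F_v$ has area
\[
\frac{\vol_{n-1}(F_v)\,|M^Tv|}{|v|\,|\det M|}.
\]
Since $|\det M|=\vol_n(V)$, we obtain
\begin{equation}\label{eq:area}
\vol_{n-1}\big(\partial(M^{-1}V)\big)=\sum_v\omega_v|M^Tv|.
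\end{equation}

Write $g_i=g_i^\perp+\sum_ja_{ij}b_j$ with $g_i^\perp$ orthogonal to all $b_j$. After subtracting from $g_i$ a suitable integer combination of $g_1,\dots,g_{i-1}$, we may assume that
\[
|g_i^\perp|^2\le A^2\Big(1+\frac{i-1}4\Big)\le tA^2.
\]
Let $z_{ij}$ be independent integer-valued random variables with mean $a_{ij}$ and variance at most $1/4$. Let $M$ have the columns $b_j$ and $g_i-\sum_jz_{ij}b_j$. These form a basis of $L$, and for every $v$,
\[
\EE|M^Tv|^2\le A^2|v|^2+t\Big(tA^2+\frac{A^2}4\Big)|v|^2\le(t+1)^2A^2|v|^2.
\]
By \eqref{eq:S}, the expectation of \eqref{eq:area} is at most $(t+1)A\,S(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:lattice}]
Apply Proposition \ref{prop:transfer} with $t=2h$ and $A=2\Lambda$, and put $P=M^{-1}V$. Since $M^{-1}L=\ZZ^n$, the integer translates of $P$ tile $\RR^n$ facet to facet. The surface area of $P$ is at most $6(2h+1)\Lambda^5\sqrt n\le\Lambda^6\sqrt n$.
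\end{proof}

\section{A random extension of a lattice}\label{sec:extension}

Throughout this section $n$ is larger than a suitable absolute constant. We fix an integer $B\ge20$, a real number $\delta$ and an integer $m$ such that
\begin{equation}\label{eq:param}
n^{-1/10}\le\delta\le10^{-4},\qquad \sqrt n\le m\le n,\qquad \log_2\frac{2en}m\le\frac1{4\delta}.
\end{equation}
Put
\[
r=\lceil\delta^2n\rceil,\qquad T=2^{\delta^3n/16},\qquad \ell=T/n^3.
\]
Note that $\delta^3n\ge n^{7/10}$, so $\ell$ is larger than any fixed power of $n$.

Let $L\subset\RR^d$ be a full-rank lattice. Let $\Gamma\subset L$ be a primitive sublattice with a nearly orthonormal basis $b_1,\dots,b_p$, where $n/4\le p\le n-r$. We first add $r$ integer coordinates:
\[
L'=L\oplus\ZZ^r,\qquad \Gamma'=\Gamma\oplus\ZZ^r.
\]
Let $q=p+r$, and let $b_{p+1},\dots,b_q$ be the standard basis of $\ZZ^r$. Then $b_1,\dots,b_q$ is a nearly orthonormal basis of $\Gamma'$. As $\Gamma'$ is primitive in $L'$, we can fix a homomorphism $s:L'\to\ZZ$ with
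\[
s(b_j)=B^{j-1},\qquad 1\le j\le q.
\]
For $\alpha\in[0,1)$ define the full-rank lattice
\[
L^+=\big\{\big(y,\ \ell(\alpha s(y)+z)\big):\ y\in L',\ z\in\ZZ\big\}\subset\RR^{d+r}\times\RR.
\]
We regard $\RR^d$ and $\RR^{d+r}$ as coordinate subspaces of $\RR^{d+r+1}$, and we write $\pi$ for the orthogonal projection onto $\RR^d$. Thus $\pi L^+=L$.

The vectors $Bb_j-b_{j+1}$, $1\le j<q$, together with $b_1$, form a basis of $\Gamma'$. They therefore generate the kernel of $s$ on $\Gamma'$, which we denote by $\Gamma^+$. It is a primitive sublattice of $L^+$ for every $\alpha$.

\begin{proposition}\label{prop:step}
There is a choice of $\alpha$ for which the following statements hold.
\begin{enumerate}
\item[(a)] If $v\in L^+$, $|v|^2\le\delta^4n$ and $\pi v\in\Gamma$, then $v\in\Gamma^+$.
\item[(b)] If $\Gamma$ has a completion in $L$ by $t$ vectors with heights at most $1$, then $\Gamma^+$ has a completion in $L^+$ by $t+2$ vectors with heights at most $1$.
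\item[(c)] There is an $L^+$-periodic set $\mathcal E\subset\RR^{d+r+1}$ of density at most $n^{-2}$ such that every $w\notin\mathcal E$ satisfies
\begin{equation}\label{eq:c1}
\dist(w,L^+)^2\le\dist(\pi w,L)^2+r,
\end{equation}
as well as the implication
\begin{equation}\label{eq:c2}
|w|^2\le\dist(w,L^+)^2+\frac m4\quad\Longrightarrow\quad\big|\{j\le q:\ |\ip w{b_j}|>1\}\big|<m.
\end{equation}
\end{enumerate}
\end{proposition}

The important feature is the last condition in \eqref{eq:param}. It allows $m/n$ to be exponentially small in $1/\delta$, while the scale in (a) is only polynomially small in $\delta$.

\begin{proof}
Choose $\alpha$ uniformly at random. We show that each statement fails with probability tending to zero, uniformly in all the data. For a nonzero integer $\sigma$ the number $\alpha\sigma$ is uniform modulo one, so
\begin{equation}\label{eq:uniform}
\PP\big(\dist(\ell\alpha\sigma,\ell\ZZ)\le a\big)\le 2a/\ell\qquad\text{for }a>0.
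\end{equation}

\medskip
\noindent\textbf{Step 1: short vectors.}
A vector as in (a) has the form $(y,\ell(\alpha s(y)+z))$ with $y=\sum_jk_jb_j\in\Gamma'$. Since $k$ is an integer vector,
\[
\sum_j|k_j|\le|k|^2\le2\delta^4n.
\]
Summing the weights $\delta^{4\sum|k_j|}$ over $\ZZ^q$, we see that the number of such $k$ is at most
\[
\delta^{-8\delta^4n}\Big(\frac{1+\delta^4}{1-\delta^4}\Big)^n\le\exp\Big(\delta^4n\big(8\ln\tfrac1\delta+3\big)\Big)\le e^{\delta^3n/100}.
\]
By \eqref{eq:uniform}, the probability that one of them with $s(y)\ne0$ gives a vector of length at most $\sqrt n$ is at most $2\sqrt n\,e^{\delta^3n/100}/\ell$. This tends to zero, because $(\ln2)/16>1/100$. If $s(y)=0$, then $\ell|z|\le\sqrt n$ forces $z=0$, and $v\in\Gamma^+$. This proves (a).

\medskip
\noindent\textbf{Step 2: heights.}
Let $\theta=\dist(b_1,\spn\Gamma^+)$. We have $b_q\equiv B^{q-1}b_1$ modulo $\Gamma^+$, so $\theta\le1.06B^{1-q}$. As $q\ge n/4$ and $\ell\le2^{n/16}$, it follows that $\theta\ell\le2^{-n/2}$.

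Consider the vectors of $L^+$ with $y\in\Gamma'$, and project them onto the orthogonal complement of $\Gamma^+$. The result is isometric to the planar lattice
\[
\{(\theta\sigma,\ \ell(\alpha\sigma+z)):\ \sigma,z\in\ZZ\},
\]
which has determinant $\theta\ell$. Let $\mu$ be the length of its shortest nonzero vector. Minkowski's theorem gives $\mu\le2\sqrt{\theta\ell}\le1$. If $\mu<\theta\ell$, then $\dist(\ell\alpha\sigma,\ell\ZZ)<\theta\ell$ for some integer $\sigma$ with $0<|\sigma|<\ell$. By \eqref{eq:uniform} this has probability at most $4\theta\ell$. Otherwise a shortest vector extends to a basis of the planar lattice with heights $\mu\le1$ and $\theta\ell/\mu\le1$.

Lift these two vectors to $L^+$. Together with $\Gamma^+$ they span $\spn\Gamma\times\RR^r\times\RR$. If we now append arbitrary lifts of the given completion of $\Gamma$, we obtain a completion of $\Gamma^+$ in which the last $t$ heights are unchanged. This proves (b).

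\medskip
\noindent\textbf{Step 3: growth of the number of residues.}
Let $D$ be a bounded fundamental domain for $L$. Then $D\times[0,1)^r\times[0,\ell)$ is a fundamental domain for $L^+$, whatever the value of $\alpha$. Let $(x,\tau)$ be uniform in this set and independent of $\alpha$, where $x\in\RR^{d+r}$ and $\tau\in[0,\ell)$. Put
\[
I=\Big\{i\le r:\ \dist(x_{d+i},\ZZ)\ge\frac{1-\delta}2\Big\}.
\]
The size of $I$ is binomial with mean $\delta r$. By Chernoff's inequality,
\begin{equation}\label{eq:I}
|I|\ge\delta r/2
\end{equation}
except with probability $e^{-\delta r/8}\le n^{-3}$. Fix $x$ satisfying \eqref{eq:I}, and define the increasing family of finite sets
\[
A_u=\{s(y):\ y\in L',\ |x-y|^2\le u\}\subset\ZZ,\qquad u\in\RR.
\]

Suppose that $|x-y|^2\le u$ and $i\in I$. Move the coordinate $y_{d+i}$ by one unit in the direction of $x_{d+i}$. This changes $|x-y|^2$ by $1-2|x_{d+i}-y_{d+i}|\le\delta$, and it changes $s(y)$ by $\pm B^{p+i-1}$. Hence every element of $A_u$ differs by a power of $B$ from at least $|I|$ elements of $A_{u+\delta}$. When $A_u$ is nonempty, Lemma \ref{lem:edges} gives
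\[
\tfrac12|I|\,|A_u|\le2|A_{u+\delta}|\log_2|A_{u+\delta}|.
\]
Together with \eqref{eq:I} and the definition of $T$, this shows that
\[
|A_{u+\delta}|\le T\quad\Longrightarrow\quad|A_u|\le\tfrac12|A_{u+\delta}|.
\]
Let $E$ be the least $u$ for which $|A_u|>T$. Iterating the last implication, we obtain
\begin{equation}\label{eq:growth}
|A_{E-a}|\le2^{1-a/\delta}\,T\qquad\text{for every }a>0.
\end{equation}
Put $E_0=\dist(x,L')^2$. Since $A_{E_0}$ is nonempty, \eqref{eq:growth} implies that $E-E_0\le\delta(1+\log_2T)$. Therefore
\begin{equation}\label{eq:E}
E+1\le E_0+\frac r2,\qquad\text{while}\qquad E_0\le\dist(\pi x,L)^2+\frac r4.
\end{equation}

\medskip
\noindent\textbf{Step 4: existence of a nearby lattice point.}
The number $E$ and the sets $A_u$ depend only on $x$. The random variables $\tau-\ell\alpha\sigma$, $\sigma\in\ZZ$, are uniform modulo $\ell$ and pairwise independent modulo $\ell$. The number of $\sigma\in A_E$ with $\dist(\tau-\ell\alpha\sigma,\ell\ZZ)\le1$ thus has mean at least $2T/\ell=2n^3$, and its variance is at most its mean. By Chebyshev's inequality,
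\begin{equation}\label{eq:near}
\dist\big((x,\tau),L^+\big)^2\le E+1
\end{equation}
except with probability $n^{-3}$. In view of \eqref{eq:E}, the bound \eqref{eq:near} implies \eqref{eq:c1} for every $w\in(x,\tau)+L^+$.

\medskip
\noindent\textbf{Step 5: few large coordinates.}
Assume \eqref{eq:near}, and suppose that \eqref{eq:c2} fails for some
\[
w=\big(x-y,\ \tau-\ell(\alpha s(y)+z)\big)\in(x,\tau)+L^+.
\]
Then $|w|^2\le E+1+m/4$. Since $|x-y|^2\ge E_0$, the square of the last coordinate of $w$ is at most $r/2+m/4\le n$. Thus
\begin{equation}\label{eq:hit}
\dist\big(\tau-\ell\alpha s(y),\ell\ZZ\big)\le\sqrt n.
\end{equation}
Choose a set $J$ of $m$ indices with $|\ip{x-y}{b_j}|>1$. Let $\varepsilon_j$ be the sign of $\ip{x-y}{b_j}$, and put $y'=y+\sum_{j\in J}\varepsilon_jb_j$. Near orthonormality gives
\[
|x-y'|^2\le|x-y|^2-2m+1.13m\le E-\frac m2.
\]
Consequently $s(y)$ belongs to the set
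\[
\mathcal B=A_{E-m/2}+\Big\{\sum_{j\in J}\pm B^{j-1}:\ J\subset\{1,\dots,q\},\ |J|=m\Big\},
\]
which depends only on $x$. By \eqref{eq:growth} and \eqref{eq:param},
\[
|\mathcal B|\le2^{1-m/(2\delta)}\,T\Big(\frac{2en}m\Big)^m\le2^{1-m/(4\delta)}\,T.
\]
The probability that some element of $\mathcal B$ satisfies \eqref{eq:hit} in place of $s(y)$ is therefore at most
\[
\frac{2\sqrt n}{\ell}|\mathcal B|\le4n^{7/2}\,2^{-\sqrt n}\le n^{-3}.
\]

Let $\mathcal E$ be the union of the cosets of $L^+$ which contain a point violating \eqref{eq:c1} or \eqref{eq:c2}. Steps 3--5 show that the expected density of $\mathcal E$ is at most $3n^{-3}$. By Markov's inequality, (c) fails with probability at most $3/n$.
\end{proof}

\section{Iterating the extension}\label{sec:iteration}

We now prove Theorem \ref{thm:lattice}.

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $h=\log^*n$, $B=20h$ and $\Lambda=B^h$.

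\medskip
\noindent\textbf{Step 1: the parameters.}
Define, by downward induction,
\[
D_{h+1}=n^{1/4},\qquad D_k=\max\{8\log_2D_{k+1},\ \Lambda^2\}\quad(1\le k\le h).
\]
For large $n$ we have $\Lambda^2\le D_1\le\dots\le D_{h+1}$, and $D_h\le n^{1/10}$.

We claim that $D_1=\Lambda^2$. Let $y_0=n$ and $y_{j+1}=\log_2y_j$. Then
\[
D_{h+1-j}\le\max\{y_j^2,\Lambda^2\}\qquad(0\le j\le h).
\]
This follows by induction on $j$, because $8\log_2\Lambda^2\le\Lambda^2$ and $16y_{j+1}\le\max\{y_{j+1}^2,256\}$. Since $0<y_h\le1$, the claim follows.

Put $\delta_k=1/D_k$, and for $1\le k\le h$ put
\[
r_k=\lceil\delta_k^2n\rceil,\qquad m_k=\lceil8h\Lambda^2\delta_{k+1}^2n\rceil.
\]
The pair $(\delta_k,m_k)$ satisfies \eqref{eq:param}. Indeed, $n^{-1/4}\le\delta_{k+1}\le\Lambda^{-2}$ gives $\sqrt n\le m_k\le n$, and
\[
\log_2\frac{2en}{m_k}\le2\log_2D_{k+1}\le\frac{D_k}4.
\]
Finally, let
\[
N_k=n-\sum_{k<i\le h}(r_i+1),\qquad0\le k\le h.
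\]
Then $N_h=n$, and
\begin{equation}\label{eq:dim}
n-N_k\le3h\delta_{k+1}^2n.
\end{equation}
In particular $N_0\ge n/2$. We write $\pi_k$ for the orthogonal projection of $\RR^n$ onto its first $N_k$ coordinates.

\medskip
\noindent\textbf{Step 2: the lattices.}
Start with $L_0=\Gamma_0=\ZZ^{N_0}$. Given $\Gamma_{k-1}\subset L_{k-1}\subset\RR^{N_{k-1}}$, apply Proposition \ref{prop:step} to the rescaled pair $B^{1-k}\Gamma_{k-1}\subset B^{1-k}L_{k-1}$, with parameters $\delta_k$ and $m_k$. Set
\[
L_k=B^{k-1}L^+\subset\RR^{N_k},\qquad\Gamma_k=B^{k-1}\Gamma^+.
\]
Denote by $b_1^{(k)},\dots,b_{q_k}^{(k)}$ the nearly orthonormal vectors used in this application. Denote by $\mathcal E_k$ the exceptional set, dilated by $B^{k-1}$.

To justify the construction, note that $B^{-k}\Gamma_k$ has the basis $b_j^{(k)}-B^{-1}b_{j+1}^{(k)}$. By induction, the singular values of this basis lie between
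\[
(1-1/B)^k\ge0.95\qquad\text{and}\qquad(1+1/B)^k\le1.06,
\]
so it is nearly orthonormal. The rank of $\Gamma_k$ is $N_k-2k\ge N_0\ge n/2$, and $q_k\le N_k\le n$. Hence the proposition applies at every step.

Let $L=L_h$. The basis of $\Gamma_h$ just described has operator norm at most $1.06\Lambda$. By (b) and induction, $\Gamma_k$ has a completion in $L_k$ by $2k$ vectors with heights at most $B^{k-1}$. This gives the basis required in the theorem.

We also have $\pi_kL=L_k$, and
\begin{equation}\label{eq:short}
v\in L_k,\quad|v|^2\le\delta_k^4n\quad\Longrightarrow\quad v\in\Gamma_k\qquad(1\le k\le h).
\end{equation}
Indeed, $\pi_{k-1}v\in\Gamma_{k-1}$. For $k=1$ this holds because $\Gamma_0=L_0$, and for $k>1$ it holds by induction, since $\delta_k\le\delta_{k-1}$. Now (a) applies to $B^{1-k}v$.

\medskip
\noindent\textbf{Step 3: a typical point of the Voronoi cell.}
Let $X$ be uniform on the Voronoi cell of $L$. Since $\pi_kL=L_k$, the point $\pi_kX$ is uniformly distributed modulo $L_k$. With probability at least $1-hn^{-2}$ we therefore have $\pi_iX\notin\mathcal E_i$ for all $1\le i\le h$. On this event, repeated use of \eqref{eq:c1} gives, for $1\le k\le h$,
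\begin{align*}
|\pi_kX|^2\le|X|^2=\dist(X,L)^2
&\le\dist(\pi_kX,L_k)^2+\Lambda^2\sum_{k<i\le h}r_i\\
&\le\dist(\pi_kX,L_k)^2+\frac{m_k}4.
\end{align*}
Hence $w=B^{1-k}\pi_kX$ satisfies the hypothesis of \eqref{eq:c2}. Putting $u_j^{(k)}=B^{1-k}b_j^{(k)}$, we conclude that
\begin{equation}\label{eq:count}
\sum_{j=1}^{q_k}\PP\big(|\ip X{u_j^{(k)}}|>1\big)\le m_k+n\cdot hn^{-2}\le m_k+1.
\end{equation}

\medskip
\noindent\textbf{Step 4: the facets of short vectors.}
Let $\omega_v$ be the facet weights of $L$. We claim that for $1\le k\le h$,
\begin{equation}\label{eq:W}
W_k:=\sum_{|v|^2\le\delta_k^4n}\omega_v|v|^2\le120h\Lambda^2\delta_{k+1}^2n.
\end{equation}
For every $v$ in this sum, \eqref{eq:short} gives $\pi_kv\in\Gamma_k$. We may thus apply Lemma \ref{lem:margin} to $B^{1-k}\pi_kv$, and obtain
\[
|\pi_kv|^2\le3B^{2k-2}\sum_j\ip v{u_j^{(k)}}^2\,\oo_{\{|\ip v{u_j^{(k)}}|\ge4\}}.
\]
Multiply by $\omega_v$ and sum over $v$. Since $|u_j^{(k)}|^2\le1.13B^{2-2k}$, the estimates \eqref{eq:tail} and \eqref{eq:count} yield
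\[
\sum_{|v|^2\le\delta_k^4n}\omega_v|\pi_kv|^2\le14(m_k+1).
\]
For the remaining coordinates we use \eqref{eq:frame} and \eqref{eq:dim}:
\[
\sum_{v\in L}\omega_v|v-\pi_kv|^2=2(n-N_k)\le6h\delta_{k+1}^2n.
\]
Adding the last two bounds proves \eqref{eq:W}.

\medskip
\noindent\textbf{Step 5: conclusion.}
We split the sum \eqref{eq:S} according to the length of $v$.

By \eqref{eq:frame} we have $\sum_v\omega_v|v|^2=2n$. Hence the vectors with $|v|^2>\delta_1^4n$ contribute at most
\[
\frac{2n}{\delta_1^2\sqrt n}=2\Lambda^4\sqrt n.
\]
For $1\le k<h$, the vectors with $\delta_{k+1}^4n<|v|^2\le\delta_k^4n$ contribute at most
\[
\frac{W_k}{\delta_{k+1}^2\sqrt n}\le120h\Lambda^2\sqrt n.
\]
The remaining nonzero vectors lie in $\Gamma_h$, by \eqref{eq:short}, and so have length at least $0.95\Lambda\ge1$. As $\delta_{h+1}^2=n^{-1/2}$, they contribute at most $W_h\le120h\Lambda^2\sqrt n$. Altogether,
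\[
S(L)\le\big(2\Lambda^4+120h^2\Lambda^2\big)\sqrt n\le3\Lambda^4\sqrt n,
\]
as claimed.
\end{proof}

\begin{remark}
The exponent $6$ in Theorem \ref{thm:main} has not been optimized. However, this construction cannot give a bounded factor. Each extension multiplies the length of the short basis by about $B$, and the number of extensions tends to infinity with $n$.
\end{remark}

\end{document}
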